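\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Eis}{\mathrm{Eis}}

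\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\begin{document}
\title{Galois descent of cuspidal cohomology of reductive groups over totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cuspidal cohomology of any connected reductive group over a totally imaginary number field descends, as a representation of the finite adelic group, to every number field of definition of its coefficients. As an application, we show that Galois conjugates of cohomological cuspidal representations are cuspidal, with the same multiplicities. This extends a theorem of Clozel on $\GL_n$. We need neither regularity of the highest weight nor an endoscopic classification.
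\end{abstract}

\section{Introduction}

Automorphic representations are defined by analysis over $\bC$, but those which contribute to cohomology have forms over number fields. One can therefore conjugate them by automorphisms of $\bC$ and ask which analytic properties survive. The most basic one is cuspidality. Our purpose is to prove that it survives for every reductive group over a totally imaginary field.

\subsection{Forms at the archimedean places}

Borel and Tits attached a Brauer class to an irreducible algebraic representation whose isomorphism class is Galois invariant (\cite{BT} Section 12). This class obstructs its descent. Hayashi expressed it by an explicit cocycle, and solved the corresponding problem for line bundles on partial flag schemes over rings \cite{Ha}. His results enter the construction of arithmetic models of $A_{\mathfrak q}(\lambda)$-modules in \cite{HJ}.

The motivation of that program is global. One wants to combine these models with forms of the finite parts, in order to put rational structures on spaces of cusp forms and to define periods. This requires descent for cuspidal cohomology itself. For a general reductive group, a rational structure on cuspidal cohomology enters \cite{J1} as a hypothesis, and the question of its rationality for nonregular weights is recorded as open in \cite{J2}.

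\subsection{Cuspidal representations}

Let $\Pi$ be the finite part of a cohomological cuspidal representation, and $\sigma\in\Aut(\bC)$. It is well known that ${}^\sigma\Pi$ is the finite part of a representation in the discrete spectrum (\cite{GR} Section 2). For $\GL_n$, Clozel proved that this representation is cuspidal and that cuspidal cohomology is rational (\cite{Cl} Th\'eor\`emes 3.13, 3.19; see also \cite{Fr} Theorem 20). There are extensions to inner forms of $\GL_n$ under a hypothesis on the Jacquet--Langlands transfer \cite{GrR}, and to certain classical groups through Arthur's classification \cite{GR}. If the highest weight is regular, there is no residual spectrum to exclude.

In general, Hecke operators do not separate the cuspidal spectrum from the residual one. For instance, whether a Saito--Kurokawa representation is cuspidal can depend on the vanishing of a central $L$-value \cite{PS}. Restriction to the boundary does not separate them either. For $\SL_2$ over a totally imaginary quartic field, the volume forms of the two hyperbolic factors are residual classes which vanish on the boundary.

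Two earlier developments are closest to our work. Nair compared the weighted cohomology of Goresky, Harder and MacPherson \cite{GHM} with weighted $L^2$-cohomology \cite{Na}; this gives a rational structure on the cohomology of the whole discrete spectrum. Rohlfs and Speh showed that certain residual representations give nonzero classes in their lowest degree \cite{RS}. Such methods were used in \cite{CK} and \cite{CKT} to prove Galois invariance of the vanishing of central $L$-values. Our problem is to account for all residual classes, including those which the boundary does not detect.

\subsection{Main Results}

Let $G$ be the Weil restriction to $\bQ$ of a connected reductive group over a totally imaginary number field. For a finite dimensional algebraic representation $E$ of $G_\bC$, let $H^i_\cusp(E)$ be the cuspidal cohomology with coefficients in $E$. It is a semisimple admissible representation of $G(\bA_f)$.

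\begin{mthm}[Section 5.3]\label{thmA}
Let $i\geq 0$.
\begin{enumerate}
\item We have ${}^\sigma H^i_\cusp(E)\cong H^i_\cusp({}^\sigma E)$ for all $\sigma\in\Aut(\bC)$.
\item If $E$ has a form over a number field $k\subset\bC$, then so does the representation $H^i_\cusp(E)$.
\end{enumerate}
\end{mthm}

For irreducible $E$ and $\Pi$, let $m(\Pi,E)$ be the sum of the cuspidal multiplicities of $\pi_\infty\otimes\Pi$ over all $\pi_\infty$ which are cohomological for $E$.

\begin{mcor}[Section 5.3]\label{corB}
We have $m({}^\sigma\Pi,{}^\sigma E)=m(\Pi,E)$. In particular, if $\Pi$ is the finite part of a cohomological cuspidal representation, then so is ${}^\sigma\Pi$.
\end{mcor}

Suppose that the isomorphism classes of $E$ and $\Pi$ are fixed by $\Aut(\bC/k)$, and that $m(\Pi,E)>0$. Let $\beta_E$ and $\beta_\Pi$ be the obstructions to their descent in the Brauer group of $k$. The class $\beta_E$ is given by the cocycle of \cite{Ha} Section 2.4.

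\begin{mcor}[Section 5.3]\label{corC}
The index of $\beta_\Pi\beta_E^{-1}$ divides $\dim\Hom(\Pi,H^i_\cusp(E))$ for every $i$. If $m(\Pi,E)=1$, then $\beta_\Pi=\beta_E$.
\end{mcor}

We deduce these results from a topological formula for cuspidal cohomology.

\begin{mthm}[Theorem \ref{thm:formula}, Section 5.3]\label{thmD}
There are graded semisimple admissible representations $\cH^\pm(E)$ of $G(\bA_f)$, constructed from Betti cohomology and equipped with compatible isomorphisms ${}^\sigma\cH^\pm(E)\cong\cH^\pm({}^\sigma E)$, such that
\[H^\bullet_\cusp(E)\oplus\cH^-(E)\cong\cH^+(E).\]
\end{mthm}

The proof has two main steps. First, we show that the constant term maps from square integrable harmonic forms for $G$ to those for its Levi subgroups have rational images. For this we use a version of weighted cohomology whose truncation is given by one inequality for each absolute simple root. It is chosen so that a certain Eisenstein series leaves only one boundary term in Stokes' formula. Secondly, we show that the cohomology lost under a constant term map is measured by a polynomial which depends only on the exponent. We can then subtract the residual spectrum without knowing what it is.

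We note two limitations. Fields with a real place are not covered (see Remark \ref{rem:real}). Theorem \ref{thmA} concerns $H^i_\cusp(E)$ as a representation; we do not claim that it is a rational subspace of Betti cohomology.

\subsection{Organization of this paper}

Section 2 contains the archimedean results. In Section 3, we locate the constant terms of square integrable automorphic forms and of Eisenstein series. Section 4 introduces the truncated cohomology groups. We combine these ingredients in Section 5.

\subsection{Notation}

We put ${}^\sigma V=V\otimes_{\bC,\sigma}\bC$, and write $c\in\Aut(\bC)$ for complex conjugation.

The group $G(\bR)$ is a connected complex reductive group, regarded as a real group. Fix a minimal parabolic $\bQ$-subgroup of $G$, a Levi factor, and a maximal compact subgroup $K\subset G(\bR)$ in good position. Parabolic $\bQ$-subgroups $P=MN$ are always standard. Let $A_P$ be the identity component of the real points of the maximal $\bQ$-split central torus of $M$. Parabolic induction at infinity is normalized.

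Let $\ft$ be the real span of the cocharacters of the abstract Cartan torus of $G_\bC$, modulo the Lie algebra of $A_G$. The Weyl group $W$ acts on it, and so does $\Aut(\bC)$ by the $\ast$-action. Identify $\ft$ with its dual by an inner product invariant under both. Let $\Phi\supset\Phi^+\supset\Delta$ be the roots, the positive roots and the simple roots. For $I\subset\Delta$, let $\Phi_I$, $w_I$ and $\rho_I$ be the root subsystem, its longest element and its half sum of positive roots. If $y\in\ft$ is $I$-antidominant, then
\begin{equation}\label{eq:anti}
w_Iy-y\in\bR_{\geq0}I,\qquad\text{and $w_Iy=y$ only if $y\in I^\perp$.}
\end{equation}

Until Section 5.3, $E$ is irreducible, and $\lambda\in\ft$ is the dominant representative of the infinitesimal character of $E^\vee$. All representations and automorphic forms transform under $A_G$ as $E^\vee$ does. We suppress the twist by the corresponding positive character of $G(\bA)$ when we discuss unitarity or growth. Set $H^\bullet(V)=H^\bullet(\fg,KA_G;V\otimes E)$.

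Let $\cA$ be the space of automorphic forms with generalized infinitesimal character $\lambda$. Let $\cA_2\supset\cA_\cusp$ be its square integrable and cuspidal parts. Then $H^\bullet_\cusp(E)=H^\bullet(\cA_\cusp)$. By \cite{BG}, $H_{(2)}(E)=H^\bullet(\cA_2)$ is the space of square integrable harmonic $E$-valued forms on
\[S=G(\bQ)\backslash G(\bA)/KA_GK_f.\]
Here and below we work at a neat level $K_f$ and tacitly pass to the direct limit.

\section{Representations of complex groups}

In this section, we set up the combinatorics and prove the local results. Throughout, we keep $\lambda$ fixed and move the parabolic subgroups.

\subsection{Cones}

Let $\fa_P^+\subset\ft$ be the open positive chamber in the Lie algebra of $A_P/A_G$.

\begin{defn}
A \emph{cone} is a subset $C=w^{-1}\fa_P^+$ of $\ft$ with $w\in W$. We write $C\leq C'$ if $C\subset\overline{C'}$. A \emph{ray} is a one dimensional cone; we identify it with its unit vector $x$. We call $x$ \emph{negative} if $\langle\lambda,x\rangle<0$.
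\end{defn}

The cones form a simplicial fan on which $\Aut(\bC)$ acts. A cone $C$ determines $P=P_C$. It also determines $w=w_C$ if we require $w\lambda$ to be dominant for $M$. Thus the cones with $P_C=P$ correspond to the infinitesimal characters $w_C\lambda$ of $M$ above $\lambda$.

We transport the root datum of $M$ by $w_C^{-1}$. Let $\fa_C$ be the span of $C$. The roots of $M$ become $\Phi_C=\Phi\cap\fa_C^\perp$, and those of $N$ become the roots which are positive on $C$. Let $s_C$ be the orthogonal projection of $\lambda$ to $\fa_C$. With $w_M$ the longest element for $M$, set
\[\theta_C=-w_C^{-1}w_Mc\,w_C,\qquad\theta=\theta_{\{0\}}.\]
Then $\theta_C\in W\theta$ is an orthogonal involution which preserves $\Phi_C\cap\Phi^+$.

Kostant's theorem gives $H^\bullet(\fn,E)=\bigoplus_{P_C=P}E_C$, where $E_C^\vee$ has infinitesimal character $w_C\lambda+\rho_P$. Each $E_C$ occurs exactly once in $\bigwedge\fn^\vee\otimes E$, and we always place it in its cohomological degree. We have ${}^\sigma(E_C)=({}^\sigma E)_{\sigma C}$.

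The pair $(M,E_C)$ is of the same kind as $(G,E)$, so all our results apply to it. Its cones are the projections to $\fa_C^\perp$ of the cones $C'\geq C$.

\subsection{Principal series}

Each $w\lambda$ is the differential of a character of a real Borel subgroup. We denote the induced representation by $X(u,\Psi)$, where $u=w^{-1}cw$ and $\Psi=w^{-1}\Phi^+$. After transport by $w^{-1}$, real parabolic subgroups and their Levi factors are described by $u$-stable sets of roots. Put
\[\Phi(u)=\{\alpha\in\Phi^+:~u\alpha\in\Phi^+\}.\]
We use the following results of Zhelobenko (see \cite{Du}) and Enright \cite{En}.
\begin{enumerate}
\item[(Z1)] The irreducible subquotient $J(u)$ of $X(u,\Psi)$ which contains the minimal $K$-type has multiplicity one and depends only on $u$. Every irreducible module with infinitesimal character $\lambda$ is $J(u)$ for a unique $u$.
\item[(Z2)] The normalized rank one intertwining operator attached to a pair $\{\alpha,u\alpha\}$ outside $\pm\Phi(u)$ is holomorphic and invertible near $\lambda$. Hence, by the Langlands classification, $J(u)$ is the unique irreducible submodule of $X(u,\Psi)$ if $\Phi(u)\subset-\Psi$.
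\item[(Z3)] If $J(u)$ is unitary, then $\theta\lambda=\lambda$ and $u=-w_I\theta$ for a $\theta$-stable set $I\subset\Delta$ with $\langle\lambda,\alpha^\vee\rangle=1$ for $\alpha\in I$. Moreover, $J(u)$ is induced from the unitary character $\lambda-\rho_I$ of the Levi subgroup $L_I$ with roots $\Phi_I$.
\end{enumerate}

For a cone $C$, let $J_C(u)$ denote the corresponding irreducible modules of $M(\bR)$ with infinitesimal character $w_C\lambda$. Their parameters $u$ fix $\fa_C$ pointwise. We say that $u$ is \emph{unitary at $C$} if $J_C(u)$ is defined and its twist by $-s_C$ is unitary. In this case (Z3) for $M$ gives a set $I=I_C(u)$ with
\begin{equation}\label{eq:unitary}
\begin{gathered}
\theta_C\lambda=\lambda-2s_C,\qquad u=-w_I\theta_C,\\
\Phi(u)\cap\Phi_C=\Phi_I^+,\qquad\tfrac12(\lambda+u\lambda)=s_C+\rho_I.
\end{gathered}
\end{equation}
We have $I\subset\Delta$, since a positive coroot on which $\lambda$ takes the value $1$ is simple. If $u$ is also unitary at the cone $0$, then $I_C(u)=I_0(u)\cap\fa_C^\perp$.

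\begin{lem}\label{lem:position}
Let $u$ be unitary at $C$.
\begin{enumerate}
\item We have $\langle s_C,\alpha\rangle>0$ for all $\alpha\in\Phi(u)\setminus\Phi_C$.
\item If $-s_C\in\overline C$, then $J(u)$ is the unique irreducible submodule of $\Ind_PJ_C(u)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\alpha$ as in (1), $u\alpha$ is a positive root outside $\Phi_I$. Hence $-\theta_C\alpha=w_Iu\alpha$ is positive, and $2\langle s_C,\alpha\rangle=\langle\lambda,\alpha-\theta_C\alpha\rangle>0$.

In the situation of (2), these roots are negative on $C$. Embed $J_C(u)$ into a principal series of $M(\bR)$ whose positive system contains $-\Phi_I^+$. Then $\Ind_PJ_C(u)$ embeds into some $X(u,\Psi)$ with $\Phi(u)\subset-\Psi$, and (Z2) applies.
\end{proof}

\begin{lem}\label{lem:tau}
Let $u$ be unitary at $0$, and $I=I_0(u)$. If $J(u)$ embeds into $\Ind_PJ_C(u)$, then $C$ is $I$-antidominant.
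\end{lem}
\begin{proof}
We have $J(u)\subset X(u,\Psi)$, where $\Psi$ contains the roots which are positive on $C$. Suppose that $\alpha\in I\cap\Psi$. Pass to a finite cover for which the fundamental weight $\varpi$ of $\alpha$ is algebraic. Let $T$ be the translation functor from $\lambda$ to $\lambda-\varpi$, and $T'$ be its adjoint. We have $TJ(u)=0$, because $J(u)$ is induced from a character of $L_I$ and $\lambda-\varpi$ is singular for $L_I$.

Let $X'$ be the principal series with the same $(u,\Psi)$ and the character $\lambda-\varpi$. Then $T'X'$ is an extension of the principal series with the characters $\lambda$ and $\lambda-\alpha$. The former is a submodule since $\alpha\in\Psi$. We get the contradiction $0\neq\Hom(J(u),T'X')=\Hom(TJ(u),X')=0$.
\end{proof}

\subsection{Relative Lie algebra cohomology}

For a real Levi subgroup $L$, put $H(L)=H^\bullet(\mathfrak l,(K\cap L)A_G;\bC)$. Since $L$ is a complex group, this is the cohomology of a compact connected Lie group, and so it is the exterior algebra on its primitive classes. If $J(u)$ is unitary, then (Z3) and \cite{BW} III.3.3 identify $H^\bullet(J(u))$ with $H(L_I)$ up to a shift. In particular, its dimension is $2^{\dim\ft^c}$, and its lowest degree part is one dimensional.

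Shapiro's lemma, the projection to $E_C$, and omission of the differentials along $A_P$ define a map
\begin{equation}\label{eq:shapiro}
H^\bullet(\Ind_PJ_C(u))\to H^\bullet(\mathfrak m,(K\cap M)A_P;J_C(u)\otimes e^{\rho_P}\otimes E_C).
\end{equation}

\begin{prop}\label{prop:uniform}
Let $u$ be unitary at $0$ and at $C$, and $I=I_0(u)$. Suppose that $\fa_C\cap I^\perp=0$ and that $J(u)$ embeds into $\Ind_PJ_C(u)$. Let $Z\subset H^\bullet(J(u))$ be the kernel of the induced map to the target of \eqref{eq:shapiro}.
\begin{enumerate}
\item The subspace $Z$ depends only on $u$ and $\fa_C$.
\item The Poincar\'e polynomial of $H^\bullet(J(u))$ is $q(t)$ times that of $H^\bullet(J(u))/Z$. Here $q$ is a polynomial with nonnegative integral coefficients which depends only on the $\Aut(\bC)$-orbit of $s_C$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $I_1=I_C(u)$, $L=L_I$ and $L_1=L_{I_1}$. By (Z3), $Y=\Ind_PJ_C(u)$ is induced from a character $\chi$ of $L_1$ along a real parabolic subgroup $Q_1$. By Lemma \ref{lem:tau}, $Q_1\cap L$ contains the negative roots of $L$. Up to a shift, \eqref{eq:shapiro} is the quotient map of $H(L_1)$ by the ideal generated by $\fa_C\subset\ft^u\cap I_1^\perp=H^1(L_1)$.

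Fix a real parabolic subgroup $Q$ with Levi factor $L$. Let $Q_2\subset Q$ be the parabolic subgroup with $Q_2\cap L=Q_1\cap L$. The intertwining operator from induction along $Q_1$ to induction along $Q_2$ is a product of operators as in (Z2). It therefore identifies the two induced modules together with their deformations in $\chi$. Hence it identifies their cohomology groups compatibly with the action of $H^1(L_1)$, and we may assume that $Q_1=Q_2$.

By (Z1), the embedding $J(u)\to Y$ is now induced, up to a scalar, from the inclusion of the constants into the functions on $L/(Q_1\cap L)$. Thus $Z$ is the kernel of the restriction $H(L)\to H(L_1)/(\fa_C)$. The space $H^1(L)=\ft^u\cap I^\perp$ meets $\fa_C$ trivially. Hence $Z$ is the ideal generated by the space $Z_0$ of primitive classes which vanish in $H(L_1)$. This proves (1), and $q$ is the Poincar\'e polynomial of $\bigwedge Z_0$.

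By \eqref{eq:unitary}, $s_C=\rho_I-\rho_{I_1}$. Let $D\subset\Delta$ be the set of simple roots with nonzero coefficient in $s_C$. It is the union of the connected components of $I$ which are not contained in $I_1$. Therefore
\begin{equation}\label{eq:D}
I=D\sqcup I'',\qquad I_1=D_1\sqcup I'',\qquad D_1=D\cap s_C^\perp,\qquad I''\perp D.
\end{equation}
The center of $L$ and the simple factors belonging to $I''$ lie in $L_1$, so they do not contribute to $Z_0$. Hence $q$ is determined by the Dynkin diagrams of the complex groups $L_D\supset L_{D_1}$. The pair $(D,D_1)$ consists of two copies of this pair of diagrams. Its isomorphism class is unchanged if $s_C$ is replaced by $\sigma s_C$.
\end{proof}

\begin{rem}\label{rem:real}
At a real place, $H(L)$ is the cohomology of a compact symmetric space. It depends on a real form which $s_C$ does not determine. This is the obstacle to extending (2), and hence our proof, to arbitrary number fields.
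\end{rem}

\section{Supports of automorphic forms}

This section describes the cones at which constant terms can be nonzero.

\subsection{Square integrable forms}

Let $\cA(C)$ be the space of automorphic forms on $N(\bA)M(\bQ)\backslash G(\bA)$ with normalized generalized infinitesimal character $w_C\lambda$ for $M$. Let $\cA_2(C)$ be the subspace induced from square integrable forms on $M$ twisted by $s_C$. For $\varphi\in\cA(C)$ and $C'\geq C$, let $\varphi_{C'}$ be the component in $\cA(C')$ of its constant term along $P_{C'}$. The \emph{support} of $\varphi$ is the union of the cones $C'$ with $\varphi_{C'}\neq0$. If $C'$ is maximal in the support, then $\varphi_{C'}$ is cuspidal.

The support of $\varphi\in\cA$ is closed. By Langlands' criterion (\cite{MW} I.4.11), $\varphi$ is square integrable if and only if all rays of its support are negative. We can apply this on $M$ as well. Write $\varphi_C$ as a polynomial on the Lie algebra of $A_P$ whose coefficients are $A_P$-eigenfunctions. These coefficients lie in $\cA_2(C)$ if
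\begin{equation}\label{eq:link}
\langle\lambda-s_C,z\rangle<0
\end{equation}
for every ray $z\notin\overline C$ which spans with $C$ a cone of the support. If $\varphi\in\cA_2$, the polynomial is constant, because $\varphi$ has a true infinitesimal character and $\lambda$ is regular.

\begin{defn}
A form $\varphi\in\cA(C)$ has \emph{type} $(u,\fa)$ if $\fa_{C'}=\fa$ and $\tau_\infty\cong J_{C'}(u)$ whenever a cuspidal representation $\tau$ occurs in the cuspidal component of some $\varphi_{C'}$.
\end{defn}

The support of such a form lies in $\fa$, and $u$ fixes $\fa$ pointwise. Conjugation of a cuspidal datum by $G(\bQ)$ multiplies $w_{C'}$ on the left by a Galois invariant element of $W$, so it does not change $(u,\fa)$. The decomposition by cuspidal support (\cite{MW} III.2, III.3) therefore shows that $\cA(C)$ and $\cA_2(C)$ are direct sums over types.

\begin{prop}\label{prop:discrete}
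Let $\varphi\in\cA_2(C)$ be a nonzero form of type $(u,\fa)$.
\begin{enumerate}
\item If $\fa\neq\fa_C$, there is a cone $C'>C$ with $\dim C'=\dim C+1$ and $0\neq\varphi_{C'}\in\cA_2(C')$.
\item The parameter $u$ is unitary at $C$, and $\varphi$ lies in a multiple of $\Ind_PJ_C(u)$.
\item For $I=I_C(u)$, we have $\fa\cap I^\perp=\fa_C$, and the support of $\varphi$ is $I$-antidominant.
\end{enumerate}
\end{prop}
\begin{proof}
We replace $G$ by $M$ to assume $C=0$, and argue by induction on the rank. The case $\fa=0$ is clear. Suppose that $\fa\neq0$.

Choose a ray $x$ of the support for which $\langle\lambda,x\rangle=-\epsilon$ is maximal. Then $\epsilon>0$ and $s_x=-\epsilon x$. Every other ray $z$ of the support satisfies
\[\langle\lambda-s_x,z\rangle\leq-\epsilon+\epsilon\langle x,z\rangle<0.\]
This proves (1).

For the rest, we may assume that $\varphi$ generates an irreducible representation $\pi$. By induction, $u$ is unitary at $x$, and the constant term embeds $\pi_\infty$ into $\Ind_PJ_x(u)$. Lemma \ref{lem:position} (2) gives $\pi_\infty\cong J(u)$, which is (2). By \eqref{eq:unitary}, $s_x=\rho_I-\rho_{I_x(u)}$, and so $I^\perp\subset x^\perp$. Since $\fa\cap I_x(u)^\perp=\bR x$ by induction, we get $\fa\cap I^\perp=0$. Finally, apply Lemma \ref{lem:tau} to the maximal cones of the support.
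\end{proof}

\subsection{Eisenstein series}

Let $x$ be a ray with $\langle\lambda,x\rangle>0$, and $P=P_x$. Let $a$ be a positive character of $P(\bA)$ which is trivial on $P(\bQ)A_G$ and nontrivial on $A_P$, extended to $G(\bA)$ by the Iwasawa decomposition. For $f\in\cA_2(x)$, expand the meromorphically continued Eisenstein series at $z=0$:
\[\sum_{\gamma\in P(\bQ)\backslash G(\bQ)}(a^zf)(\gamma g)=\sum_nz^n\Eis_n(f)(g).\]

\begin{prop}\label{prop:eis}
Let $f\neq0$ have type $(u,\fa)$, and $I=I_x(u)$.
\begin{enumerate}
\item Each $\Eis_n(f)\in\cA$ has type $(u,\fa)$, and its support is $I$-antidominant.
\item We have $\Eis_0(f)_x=f$, and $\Eis_n(f)_x=0$ for $n<0$.
\item The form $\Eis_n(f)$ is square integrable for $n<0$.
\end{enumerate}
\end{prop}
\begin{proof}
The cuspidal components of the Eisenstein series are the sums of the images of those of $a^zf$ under the standard intertwining operators \cite{BL}. These operators are indexed by the elements $v$ of the rational Weyl group which keep the positive roots of $M$ positive and carry the relevant Levi subgroup to a standard one. Thus a cuspidal component of $f$ at $C\geq x$ produces terms of the same type at cones $C'$ on which the roots of $\Phi_x$ have the same signs as on $C$. Since $I\subset\Phi_x$, Proposition \ref{prop:discrete} gives (1).

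We have $C'\geq x$ only if $v$ keeps $\fa_P^+$ dominant, that is, only if $v=1$. An automorphic form is determined by its cuspidal components, so (2) follows.

For (3), we select a leading exponent as in \cite{Fr}. Suppose that $\psi=\Eis_n(f)$ is not square integrable for some $n<0$. Then its support contains a nonnegative ray, and hence a cone $C\neq0$ with $s_C\in\overline C$. Among such cones, choose one with $|s_C|$ maximal, and then with $\dim C$ maximal.

We claim that \eqref{eq:link} holds. Let $C'$ be a cone of the support spanned by $C$ and a further ray $z$. If $\langle\lambda-s_C,z\rangle=0$, then $s_{C'}=s_C$, against the maximality of the dimension. If $\langle\lambda-s_C,z\rangle>0$, the point of $\overline{C'}$ nearest to $\lambda$ is longer than $s_C$. It equals $s_{C''}$ for the cone $C''$ containing it, against the maximality of the length.

By the claim and Proposition \ref{prop:discrete}, $u$ is unitary at $C$. Lemma \ref{lem:position} (1) shows that the roots in $I\subset\Phi(u)$ are nonnegative on $C$. Together with (1), this gives $C\subset\fa\cap I^\perp=\bR x$. As $s_C\in\overline C$, the cone $C$ is the ray $x$. This contradicts (2).
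\end{proof}

\begin{rem}\label{rem:dual}
For the coefficients $E^\vee$, we label cones by means of $-\lambda$, and types by means of contragredient representations. The results above then hold with the signs reversed: rays with $\langle\lambda,x\rangle>0$ play the role of negative rays, and supports are $I$-dominant. Square integrable forms with different cuspidal supports are orthogonal, and their cuspidal supports are stable under Hermitian duality (\cite{MW} III.3). Hence the perfect pairing of $H_{(2)}(E)$ with $H_{(2)}(E^\vee)$ vanishes between different types.
\end{rem}

\section{Truncated cohomology}

We now attach a cohomology theory to an arbitrary set of rays. The construction is that of \cite{GHM}, with the linear weight profile replaced by a choice of Kostant constituents (cf.\ \cite{Sa}).

\subsection{Definition and Galois conjugation}

Let $\overline S$ and $\widehat S$ be the Borel--Serre and the reductive Borel--Serre compactifications. The closed face $\partial_P\overline S$ is a flat bundle of nilmanifolds over the Borel--Serre compactification $\overline S_P$ of the stratum $S_P\subset\widehat S$. Objects attached to $(S_P,E_C)$ will be written $H_{(2)}(C)$ and so on. They are obtained from those of $(M,E_C)$ by induction from $P(\bA_f)$.

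An $N$-invariant form on or near $\partial_P\overline S$ is a form on the base with values in $\bigwedge\fn^\vee\otimes E$. We say that it is \emph{of class $C$} if its values lie in $E_C$. Let $e_C$ be the averaging along the nilmanifolds followed by the projection to $E_C$. It commutes with $d$. If $C\leq C'$, then forms of class $C'$ are of class $C$, and $e_{C'}e_C=e_{C'}$. This follows from the multiplicity one property of $E_{C'}$.

\begin{defn}
Let $\Xi$ be a set of rays. A cone is \emph{allowed} if all its rays belong to $\Xi$. Let $\Omega^\Xi$ be the complex of smooth $E$-valued forms on $\overline S$ which, near each face, are pulled back by the geodesic retraction from a sum of forms of allowed classes. We denote its cohomology by $W^\Xi(E)$.
\end{defn}

For the negative and the nonpositive rays we write $W^-$ and $W^+$ respectively. These are the middle weighted cohomology groups of \cite{GHM}.

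For $x\in\Xi$, let $\Omega^\Xi(x)$ be the complex on $(S_P,E_x)$ defined by the projections of those $z\in\Xi$ which span a two dimensional cone with $x$. By partitions of unity, the boundary value of class $x$ gives an exact sequence
\begin{equation}\label{eq:exact}
0\to\Omega^{\Xi\setminus\{x\}}\to\Omega^\Xi\xrightarrow{r_x}\Omega^\Xi(x)\to0.
\end{equation}
Let $\delta$ denote its connecting homomorphism.

Let $\Xi'$ be the complement of $\Xi$. Integration along the nilmanifolds pairs $E_C$ perfectly with $(E^\vee)_C$, and trivially with the other constituents. By Stokes' formula, integration therefore pairs $W^\Xi(E)$ with $W^{\Xi'}(E^\vee)$. Moreover, if $\delta$ is formed for $E^\vee$ and $\Xi'\cup\{x\}$, then
\begin{equation}\label{eq:stokes}
\langle\eta,\delta\omega\rangle=\pm\langle r_x\eta,\omega\rangle\qquad(\eta\in W^\Xi(E)).
\end{equation}

\begin{prop}\label{prop:betti}
There are $\sigma$-linear $G(\bA_f)$-equivariant bijections
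\[\sigma_\ast:W^\Xi(E)\to W^{\sigma\Xi}({}^\sigma E).\]
They are natural in $E$, and compatible with composition, with enlarging $\Xi$, and with the maps $r_x$. If $G$ splits and $E$ is defined over a number field $k'$, the resulting action of $\Aut(\bC/k')$ comes from a $k'$-structure.
\end{prop}
\begin{proof}
For $Q\subset P$, let $\cD(Q,P)$ be the complex of sums of forms on $\partial_Q\overline S$ of allowed classes $C$ with $P_C=P$. For $Q'\subset Q\subset P\subset P'$, we have the restriction $\cD(Q,P)\to\cD(Q',P)$ and the inclusion $\cD(Q,P)\to\cD(Q,P')$. The pairs $Q\subset P$ index the cells of a cube, and we form the total cellular complex $\Tot\cD$. Boundary values define a chain map $\Omega^\Xi\to\Tot\cD$.

Filter both sides by the corank of $P$. The graded pieces of this map are the maps from compactly supported forms on $(S_P,E_C)$ to the Mayer--Vietoris complexes formed by $\overline S_P$ and its closed faces. They are quasi-isomorphisms, so $\Tot\cD$ computes $W^\Xi(E)$.

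To make $\cD$ algebraic, let $\cL_Q$ be the $\bQ$-variety of Levi subgroups of $Q$. It is an affine space, and $\cL_Q=\cL_P\times\cL_{Q/N_P}$ for $Q\subset P$. The horospherical decomposition exhibits $\cL_Q(\bR)$ as a direct factor of the universal cover of $\partial_Q\overline S$, compatibly with these products.

Let $\cK(Q,P)$ be the complex of $N_P$-invariant algebraic $E$-valued forms on $\cL_Q$ whose $\cL_P$-part lies in the sum of the allowed $E_C$. It is a resolution of this sum by algebraic representations of $Q/N_P$. It thus defines a complex of local systems on $\partial_Q\overline S_P$, which we treat as the direct limit of its subcomplexes of finite rank. The wedge product maps the de Rham complex with these coefficients to $\cD(Q,P)$. This map is a quasi-isomorphism, since it is left inverse to the augmentation.

Both kinds of transition maps are now induced by maps of spaces and morphisms of local systems. We may therefore replace de Rham complexes by singular cochains throughout the cube. The resulting complex is defined over $k'$, and its twist by $\sigma$ is the complex for $({}^\sigma E,\sigma\Xi)$. The map $r_x$ is the projection to the terms with $C\geq x$. All the assertions follow.
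\end{proof}

\subsection{Classes of automorphic forms}

If $\Xi$ consists of negative rays, the elements of $\Omega^\Xi$ are square integrable, and harmonic projection gives $\pr:W^\Xi(E)\to H_{(2)}(E)$. Since $S$ is complete, the pairing of two closed square integrable forms equals that of their harmonic projections.

A differential form with coefficients in $\cA$ is \emph{supported in $\Xi$} if all rays in the supports of its coefficients belong to $\Xi$. Suppose that $h\in H_{(2)}(E)$ and that $h_x$ has coefficients in $\cA_2(x)$. Then
\begin{equation}\label{eq:hx}
e_xh_x=h^x+d\log a\wedge\beta\qquad\text{with }h^x,\beta\in H_{(2)}(x).
\end{equation}
The assignment $h\mapsto h^x$ is the constant term followed by \eqref{eq:shapiro}.

\begin{prop}\label{prop:classes}
One can attach to each closed form $\psi$ supported in $\Xi$ a class $[\psi]\in W^\Xi(E)$, compatibly with enlarging $\Xi$, such that the following hold.
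\begin{enumerate}
\item For $h\in H_{(2)}(E)$, the class $[h]\in W^-(E)$ satisfies $\pr[h]=h$.
\item For $h$ as in \eqref{eq:hx} and $x\in\Xi$, we have $r_x[h]=[h^x]$.
\item Let $\psi$ be a not necessarily closed form supported in $\Xi\ni x$. If $d\psi$ is supported in $\Xi\setminus\{x\}$ and $\psi_x$ is the pullback of $\omega\in H_{(2)}(x)$, then $[d\psi]=\pm\delta[\omega]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cE$ be the direct image on $\widehat S$ of the de Rham complex of $(S,E)$. The operator $e_C$ acts on its restriction to the closure of $S_P$; let $\cE_C$ be the image. These are complexes of fine sheaves, and the operators $e_{C'}$ make them a diagram indexed by the cones. For any such diagram, put
\[T^\Xi(\cE)=\Tot\Big(\bigoplus_{C\text{ has no ray in }\Xi}\cE_C[-\dim C]\Big),\]
with the simplicial differential.

At a point of $S_Q$, the cohomology of $\cE_C$ is the sum of the $E_{C'}$ with $P_{C'}=Q$ and $C'\geq C$, by van Est's theorem. Hence $E_{C'}$ contributes to $T^\Xi(\cE)$ the augmented cochain complex of the simplex on its rays outside $\Xi$. This is acyclic unless $C'$ is allowed. It follows that the inclusion into the term $C=0$ is a quasi-isomorphism $\Omega^\Xi\to\Gamma(\widehat S,T^\Xi(\cE))$.

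Let $\cF_C$ be the complex of forms of class $C$ with coefficients in $\bigoplus_{P_{C'}=P_C}\cA(C')$. Let $\cF'_C$ be its quotient with coefficients in $\cA(C)$. The projection is a quasi-isomorphism by Wigner's lemma. A closed form supported in $\Xi$ is a cocycle of $T^\Xi(\cF')$, and we define its class through
\begin{equation}\label{eq:zigzag}
T^\Xi(\cF')\xleftarrow{\sim}T^\Xi(\cF)\to\Gamma(\widehat S,T^\Xi(\cE))\xleftarrow{\sim}\Omega^\Xi.
\end{equation}

For each diagram, $T^{\Xi\setminus\{x\}}$ is the mapping fiber of the map from $T^\Xi$ to the complex formed by the cones whose only ray in $\Xi$ is $x$. Pullback along $A_P$ maps the diagram \eqref{eq:zigzag} for $(S_P,E_x)$ to these latter complexes. For $\cE$, this pullback is a quasi-isomorphism by the stalk computation, and it identifies the fiber sequence with \eqref{eq:exact}. This proves (3). It also proves (2), since $d\log a\wedge\beta=d(\log a\cdot\beta)$.

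For (1), we use the local computation of \cite{Zu} and \cite{Na} in the following form. Near a point of $S_Q$, let $b$ denote the $A_Q$-coordinate. Let $\cB\subset\cE$ consist of the forms whose coefficients, with all their right derivatives, are locally $O(b^{(1-\epsilon)\rho_Q})$ for some $\epsilon>0$. It is fine and stable under the $e_C$, and its global sections are square integrable. We claim that its cohomology at such a point is the sum of those $E_{C'}$, $P_{C'}=Q$, whose rays are all negative.

Indeed, let $(N_j)$ be the upper central series of $N=N_Q$. Consider the coefficient functions which are $N_j$-invariant and have average zero along $N_{j+1}$. The sum of the squares of a basis of $\fn_{j+1}/\fn_j$ is central in $U(\fn/\fn_j)$. By Fourier expansion it acts invertibly on these functions, since $\mathrm{Ad}(b)^{-1}$ is bounded on $\fn$. They therefore have no $\fn$-cohomology, and we are reduced to $N$-invariant forms. Kostant's theorem reduces us further to forms of the classes $C'$.

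In a flat frame and the coordinates $r_i=\log b^{\alpha_i}$, the bound on such a form reads $O(\exp\sum_i c_ir_i)$. For small $\epsilon$, we have $c_i>0$ if the $i$th ray of $C'$ is negative, and $c_i<0$ otherwise. Integrate in $r_i$ from a finite point in the first case and from infinity in the second. Together with the Poincar\'e lemma on $S_Q$, this proves the claim.

Now let $\Xi$ be the set of negative rays. By the claim, $\Omega^\Xi\to\Gamma(\widehat S,T^\Xi(\cB))$ is also a quasi-isomorphism. In \eqref{eq:zigzag} we may restrict the coefficients to the components of constant terms of $\cA_2$. These satisfy the bounds defining $\cB$ (\cite{MW} I.4.1). Taking the term $C=0$, we see that $h$ differs from a representative of $[h]$ by the differential of a global section of $\cB$. This gives (1).
\end{proof}

\begin{cor}[cf.\ \cite{Na}]\label{cor:nair}
The map $\pr:W^-(E)\to H_{(2)}(E)$ is surjective, and its kernel is that of $W^-(E)\to W^+(E)$. Hence $\sigma_\ast$ induces a bijection $H_{(2)}(E)\to H_{(2)}({}^\sigma E)$.
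\end{cor}
\begin{proof}
The pairing of $W^\Xi(E)$ with $W^{\Xi'}(E^\vee)$ is perfect. For $\Xi=\emptyset$ this is Poincar\'e duality. The general case follows from \eqref{eq:exact}, \eqref{eq:stokes} and the five lemma, by induction on the rank and on $\Xi$. Thus the kernel of $W^-\to W^+$ is the annihilator of the square integrable classes for $E^\vee$. Now apply Proposition \ref{prop:classes} (1) to $E$ and $E^\vee$.
\end{proof}

\section{Descent}

In this section, we prove the rationality of the constant term maps, and use them to remove the residual spectrum. By Corollary \ref{cor:nair}, we may assume that $\cA_2\neq0$.

\subsection{Constant term maps}

Let $\Gamma_0\subset\Aut(\bC)$ be the normal subgroup generated by the products of two conjugates of $c$. The following is a form of strong purity (cf.\ \cite{Cl} Lemme 4.9).

\begin{lem}\label{lem:pure}
If $\cA_2(C)\neq0$, then $w_C$ commutes with $\Gamma_0$. In particular, $\Gamma_0$ fixes $\fa_C$ pointwise.
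\end{lem}
\begin{proof}
Put $\mu=w_C\lambda$ and $s=w_Cs_C$. By \eqref{eq:unitary}, $c\mu=-w_M(\mu-2s)$. By Corollary \ref{cor:nair} for $M$, the same equation holds for every $\sigma\mu$. Since $s$ and $w_M$ are Galois invariant, all conjugates of $c$ agree on $\mu$. Hence $\Gamma_0$ fixes $\mu$, and likewise $\lambda$. The assertion follows because $\lambda$ is regular.
\end{proof}

\begin{defn}
Let $u$ be unitary at $0$, and $I=I_0(u)$. For a subspace $\fb\subset\ft$, put $I_\fb=I\cap\fb^\perp$. The type $(u,\fa)$ is \emph{good for $\fb$} if $\fa\cap I_\fb^\perp=\fb$ and the projection of $\lambda$ to $\fb$ is $\rho_I-\rho_{I_\fb}$.
\end{defn}

By \eqref{eq:unitary} and Proposition \ref{prop:discrete},
\begin{equation}\label{eq:good}
\text{a type which occurs in both $\cA_2$ and $\cA_2(C)$ is good for $\fa_C$.}
\end{equation}

\begin{cons}
Let $x$ be a negative ray with $\cA_2(x)\neq0$. Let $\Xi(x)$ consist of $x$ and of the negative $\Gamma_0$-fixed rays $z$ with
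\[0\neq-(z+\theta_xz)\in\bR_{\geq0}\Delta.\]
\end{cons}

\begin{lem}\label{lem:Xi}
\begin{enumerate}
\item We have $\sigma\Xi(x)=\Xi(\sigma x)$, the latter being formed for ${}^\sigma E$.
\item Every $z\in\Xi(x)\setminus\{x\}$ satisfies $\langle\lambda-s_x,z\rangle<0$.
\item If $\varphi\in\cA_2$ has a type which is good for $\bR x$, then $\varphi$ is supported in $\Xi(x)$, and $\varphi_x\in\cA_2(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $z$ is fixed by $\Gamma_0$, then so is $w_xz$ by Lemma \ref{lem:pure}. All conjugates of $c$ then agree on $w_xz$, so $\theta_{\sigma x}\sigma z=\sigma\theta_xz$. This gives (1). Part (2) follows from $2\langle\lambda-s_x,z\rangle=\langle\lambda,z+\theta_xz\rangle$.

For (3), put $I_1=I\cap x^\perp$. Both $\theta_x$ and $w_{I_1}w_I\theta$ lie in $W\theta$ and send $\lambda$ to $\lambda-2s_x$. Hence they are equal, and $u=-w_{I_1}\theta_x$. A ray $z$ of the support is negative, $I$-antidominant and fixed by $u$. It is fixed by $\Gamma_0$, by Lemma \ref{lem:pure} applied to a maximal cone. By \eqref{eq:anti},
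\[-(z+\theta_xz)=w_{I_1}z-z\in\bR_{\geq0}\Delta.\]
This vanishes only if $z\in\fa\cap I_1^\perp=\bR x$, that is, only if $z=x$. The last assertion follows from (2) and \eqref{eq:link}.
\end{proof}

Define $\kappa_x:\cA_2\to\cA_2(x)$ by $\varphi\mapsto\varphi_x$ on the types which are good for $\bR x$, and by zero on the other types. We use the same symbol for the induced map $H_{(2)}(E)\to H_{(2)}(x)$. Put $U_x=\pr W^{\Xi(x)}(E)$. For all remaining rays, put $\kappa_x=0$ and $U_x=H_{(2)}(E)$.

\begin{thm}\label{thm:rational}
The space $U_x$ contains the components of all types which are good for $\bR x$. We have $\sigma_\ast U_x=U_{\sigma x}$, and $\sigma_\ast\kappa_x=\kappa_{\sigma x}\sigma_\ast$ on $U_x$.
\end{thm}
\begin{proof}
We may assume that $\Xi=\Xi(x)$ is defined. The first assertion follows from Lemma \ref{lem:Xi} (3) and Proposition \ref{prop:classes} (1). By Lemma \ref{lem:Xi} (2), the map $\pr\circ r_x$ is defined on $W^\Xi(E)$. In view of Proposition \ref{prop:betti} and Lemma \ref{lem:Xi} (1), it suffices to prove
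\begin{equation}\label{eq:key}
\pr(r_x\eta)=\kappa_x(\pr\eta)\qquad(\eta\in W^\Xi(E)).
\end{equation}

Let $\omega\neq0$ be a square integrable harmonic form on $(S_P,(E^\vee)_x)$ of type $(u,\fa)$, and $I_1=I_x(u)$. Regard it as a closed form on $P(\bQ)\backslash G(\bA)/KA_G$. By Remark \ref{rem:dual}, Proposition \ref{prop:eis} applies to its coefficients. Put
\[\psi=\Eis_0(\omega),\qquad R\omega=\Eis_{-1}(d\log a\wedge\omega).\]
From $d(a^z\omega)=z\,a^zd\log a\wedge\omega$ we get $d\psi=R\omega$. The form $R\omega$ is closed and has square integrable automorphic coefficients, so it is harmonic. By \eqref{eq:good}, it vanishes unless $(u,\fa)$ is good for $\bR x$. We also have $\psi_x=\omega$ and $(R\omega)_x=0$.

Every ray $z$ in the support of $\psi$ or $R\omega$ is $I_1$-dominant and fixed by $u=-w_{I_1}\theta_x$. Hence
\[-(z+\theta_xz)=w_{I_1}z-z\in\bR_{\leq0}\Delta,\]
and $z\notin\Xi\setminus\{x\}$. Thus $\psi$ is supported in $\Xi'\cup\{x\}$, and $R\omega$ is supported in $\Xi'$. Proposition \ref{prop:classes} (3) gives $[R\omega]=\pm\delta[\omega]$. By \eqref{eq:stokes} and Proposition \ref{prop:classes} (1), we obtain
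\[\langle\pr(r_x\eta),\omega\rangle=\pm\langle\pr\eta,R\omega\rangle.\]

Since $\omega$ is arbitrary, $\pr(r_x\eta)$ depends only on the sum $h$ of the good components of $\pr\eta$. We may therefore replace $\eta$ by $[h]\in W^\Xi(E)$. Then $\pr(r_x[h])=h^x$ by Proposition \ref{prop:classes}, which is \eqref{eq:key}.
\end{proof}

\subsection{A formula for cuspidal cohomology}

A \emph{chain} is a sequence $\gamma=(0=C_0<C_1<\dots<C_n)$ of cones with $\dim C_j=j$. We say that it \emph{ends in} $\fa_{C_n}$. Each $C_j$ defines a ray for the Levi subgroup of $C_{j-1}$. Composition therefore gives maps
\[\kappa_\gamma:\cA_2\to\cA_2(C_n),\qquad\kappa_\gamma:H_{(2)}(E)\to H_{(2)}(C_n).\]
Let $\Sigma$ be a set of chains which end in the same subspace $\fb$. Put $\kappa_\Sigma=\bigoplus_{\gamma\in\Sigma}\kappa_\gamma$, and let $V_\Sigma$ be the image of $H_{(2)}(E)$ under $\kappa_\Sigma$. If $\kappa_\Sigma\neq0$, let $q_\fb$ be the polynomial attached by Proposition \ref{prop:uniform} to the projection of $\lambda$ to $\fb$.

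Brackets will denote classes in the Grothendieck group of graded semisimple admissible representations of $G(\bA_f)$, on which $t$ acts by shifting the degree. Terms with $\kappa_\Sigma=0$ are omitted.

\begin{prop}\label{prop:image}
\begin{enumerate}
\item We have $[H^\bullet(\cA_2/\ker\kappa_\Sigma)]=q_\fb(t)[V_\Sigma]$.
\item We have $\sigma_\ast V_\Sigma=V_{\sigma\Sigma}$.
\end{enumerate}
\end{prop}
\begin{proof}
The maps $\kappa_\gamma$ preserve types, so for (1) we may consider a single type. By Proposition \ref{prop:discrete}, the corresponding summand of $\cA_2$ is $J(u)\otimes U$ for a representation $U$ of $G(\bA_f)$. By (Z1), each $\kappa_\gamma$ which is nonzero on it is the tensor product of an embedding $J(u)\to\Ind_PJ_{C_n}(u)$ and a map $f_\gamma$ on $U$. In this case $\fb\cap I^\perp\subset\fa\cap I^\perp=0$, so Proposition \ref{prop:uniform} applies, with the same $Z$ for all such $\gamma$. The image in cohomology is thus
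\[(H^\bullet(J(u))/Z)\otimes\Big(U\Big/\bigcap_\gamma\ker f_\gamma\Big).\]
Since $q_\fb$ does not depend on $u$, (1) follows.

For (2), suppose that $\kappa_\gamma\neq0$, and put $\fb_j=\fa_{C_j}$. Then some type is good for all the $\fb_j$. We claim that every type which is good for $\fb$ has this property. For such a type, write $I=D\sqcup I''$ as in \eqref{eq:D}. Here $D$ depends only on $\fb$, and $I''\subset\fb^\perp$. With $D_j=D\cap\fb_j^\perp$, we have
\[\rho_I-\rho_{I_{\fb_j}}=\rho_D-\rho_{D_j},\qquad\fa\cap I_{\fb_j}^\perp=\fb\cap D_j^\perp.\]
The right hand sides do not depend on the type, and the claim follows.

Let $U_\gamma\subset H_{(2)}(E)$ consist of the elements whose successive images along $\gamma$ lie in the subspaces of Theorem \ref{thm:rational}. That theorem shows that $\sigma_\ast U_\gamma=U_{\sigma\gamma}$, and that $\kappa_\gamma$ commutes with $\sigma_\ast$ on $U_\gamma$. By the claim, $U_\gamma$ contains all types which are good for $\fb$, while $\kappa_\gamma$ kills the other types. Together with (1), this shows first that $\kappa_\gamma\neq0$ if and only if $\kappa_{\sigma\gamma}\neq0$. We may thus discard the zero maps from $\Sigma$. Then $V_\Sigma=\kappa_\Sigma(\bigcap_\gamma U_\gamma)$, and (2) follows.
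\end{proof}

Consider flags $\fb_\bullet=(0=\fb_0\subsetneq\fb_1\subsetneq\dots\subsetneq\fb_m)$ of spans of cones, where $m\geq0$. There are finitely many. Let $\Sigma(\fb_\bullet)$ be the set of chains which end in $\fb_m$ and contain a cone spanning each $\fb_j$.

\begin{thm}\label{thm:formula}
We have
\[[H^\bullet_\cusp(E)]=\sum_{\fb_\bullet}(-1)^mq_{\fb_m}(t)\,[V_{\Sigma(\fb_\bullet)}].\]
\end{thm}
\begin{proof}
Let $\cA_2[\fa]$ be the sum of the components of $\cA_2$ of the types $(u,\fa)$, as $u$ varies. Then $\cA_2[0]=\cA_\cusp$. For a set $\Sigma$ of chains which end in $\fb$, put
\[n(\Sigma)=[H^\bullet(\cA_2[\fb]/(\cA_2[\fb]\cap\ker\kappa_\Sigma))].\]
For $\fa\supset\fb$, let $\Sigma_\fa$ be the set of chains which end in $\fa$ and prolong a member of $\Sigma$.

The map $\kappa_\Sigma$ kills $\cA_2[\fa]$ unless $\fa\supset\fb$. In that case, $\kappa_\Sigma$ and $\kappa_{\Sigma_\fa}$ have the same kernel on $\cA_2[\fa]$. Indeed, let $\varphi$ have type $(u,\fa)$ and $\kappa_\gamma\varphi\neq0$. Repeated use of Proposition \ref{prop:discrete} (1) and \eqref{eq:good} prolongs $\gamma$ to a chain $\gamma'$ which ends in $\fa$ and satisfies $\kappa_{\gamma'}\varphi\neq0$. Proposition \ref{prop:image} (1) now gives
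\[n(\Sigma)=q_\fb(t)[V_\Sigma]-\sum_{\fa\supsetneq\fb}n(\Sigma_\fa).\]
Iterate this identity, starting from the chain of length zero.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $\cH^+(E)$ and $\cH^-(E)$ be the direct sums of the terms in Theorem \ref{thm:formula} with $m$ even and odd respectively. Here multiplication by a polynomial means a direct sum of shifted copies. By Propositions \ref{prop:uniform} (2) and \ref{prop:image} (2), $\sigma_\ast$ carries the summand for $(E,\fb_\bullet)$ onto the summand for $({}^\sigma E,\sigma\fb_\bullet)$. For reducible $E$, put $\cH^\pm(E)=\bigoplus_{E'}\Hom(E',E)\otimes\cH^\pm(E')$, where $E'$ runs through the irreducible representations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Part (1) follows from Theorem \ref{thmD} by comparing multiplicities, which are finite.

For (2), let $E_k$ be a $k$-form of $E$. The maps $\sigma_\ast$ define a semilinear action of $\Aut(\bC/k)$ on $\cH^\pm(E)$. By Proposition \ref{prop:betti}, its restriction to a finite extension of $k$ comes from a rational structure. Galois descent thus gives $k$-forms $\cH^\pm_k$. They are semisimple for the commuting actions of $G(\bA_f)$ and $\End(E_k)$. Since $\cH^-_k$ embeds into $\cH^+_k$ after extension of scalars to $\bC$, it does so over $k$. The quotient $H^\bullet_k$ is a $k$-form of $H^\bullet_\cusp(E)$, and it carries an action of $\End(E_k)$.
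\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
By the beginning of Section 2.3, the multiplicity of $\Pi$ in $H^\bullet_\cusp(E)$ is $2^{\dim\ft^c}m(\Pi,E)$. Now apply Theorem \ref{thmA} (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Let $E_k$ be the irreducible representation over $k$ with $E_k\otimes_k\bC\cong E^{\oplus d}$. Form $H^\bullet_k$ for it as above. It contains an irreducible representation $\Pi_k$ with $\Pi_k\otimes_k\bC\cong\Pi^{\oplus d'}$. The algebras $B=\End(E_k)$ and $B'=\End(\Pi_k)$ are central division algebras of degrees $d$ and $d'$, which represent $\beta_E$ and $\beta_\Pi$.

The space $\Hom(\Pi_k,H^i_k)$ is a module over $B\otimes_k(B')^{\mathrm{op}}$, and its dimension over $k$ is $dd'\dim\Hom(\Pi,H^i_\cusp(E))$. The simple module of this algebra has dimension $dd'$ times the index. This proves the divisibility. If $m(\Pi,E)=1$, take the lowest degree in which $\Pi$ occurs; its multiplicity there is one.
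\end{proof}

\end{document}
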